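\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Continuity of the phase transition and the height of the plateau\\
for all $n$-vector models in dimensions 3 and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
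We prove that the phase transition of the nearest-neighbour $n$-vector (spin $O(n)$) model on $\Z^d$ is continuous for every $n\ge2$ and every $d\ge3$. The spontaneous magnetisation $m_*(\beta)$ is a continuous function of $\beta$, and hence vanishes at the critical point. At every temperature, each ergodic Gibbs measure has a magnetisation of length $m_*(\beta)$ and is invariant under the orthogonal maps which fix that vector. On a large torus, the average spin is asymptotically uniform on the sphere of radius $m_*(\beta)$, and the two-point function has a plateau of limiting height $m_*(\beta)^2/n$. The proof uses no Griffiths or Ginibre inequality for vector spins. It combines a Lee--Yang theorem with a weak random transverse field, tuned so that the most strongly magnetised phase makes an angle $\pi/4$ with the applied field.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

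The $n$-vector model places a unit vector of $\R^n$ at each site of $\Z^d$ and favours the alignment of neighbours. It is the XY model for $n=2$ and the classical Heisenberg model for $n=3$. Fr\"ohlich, Simon and Spencer \cite{FSS} proved in 1976 that it is ordered at low temperature when $d\ge3$. The transition is expected to be continuous for every $n$.

On a torus of volume $V$, the two-point function stops decaying at large distances and settles on a \emph{plateau}. Park and Slade \cite{PS}, building on \cite{MPS}, computed the plateau near the critical point for the weakly-coupled hierarchical $n$-component $|\varphi|^4$ model in dimensions $d\ge4$. Its height is of order $V^{-1/2}$, up to a logarithm when $d=4$, and it follows a universal profile. Their Problem~1 asks for the same picture for all $n$-vector models on $\Z^d$. There has since been progress for the Ising model \cite{LPS} and for the weakly-coupled Euclidean $|\varphi|^4$ model \cite{Park}. For the $n$-vector models, a more basic question comes first. The conjecture presupposes that the transition is continuous, so that the critical plateau tends to zero at all. This is the question we answer.

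For the Ising model, continuity was proved in \cite{AF} for $d\ge4$ and in \cite{ADS} for $d=3$. Its translation-invariant Gibbs measures were classified in \cite{Bod,Rao}. For the XY model, Ginibre's inequality \cite{Gin} gives a classification outside a countable set of temperatures \cite{MMP}, but that set could contain the critical point. The preprint \cite{Zhou} addresses continuity for the XY model on $\Z^3$, while \cite{DL} lists it as open for all $d\ge3$. For $n\ge3$ we know of no published proof in any dimension. Some correlation inequalities survive for $n=3,4$ \cite{Dun76}, but for general $n$ their absence is the recognised obstacle to the study of Gibbs measures; see, e.g., \cite[Remark~4]{GM}. Symmetry and reflection positivity cannot suffice, since nonlinear variants of the model have first-order transitions \cite{ES}.

Our results have the following features:
\begin{itemize}
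\item They hold for every $n\ge2$ and every $d\ge3$, with no small parameter.
\item They hold at every temperature, so they also exclude jumps of the magnetisation inside the ordered phase.
\item They identify the limiting law of the average spin and the limiting height of the plateau, locally uniformly in the temperature. They do not give the rate at which the critical plateau vanishes, so Problem~1 of \cite{PS} remains open for these models.
\end{itemize}

The idea is as follows. Suppose that two phases with different magnetisations coexist. We favour the less magnetised one by a small perturbation, and then bring back the other with a magnetic field. This ought to produce a transition at a nonzero field, which the Lee--Yang theorem forbids. There are two difficulties. The perturbation must preserve the Lee--Yang property, and a continuum of intermediate phases might make the change analytic.

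We overcome the first difficulty with a random field orthogonal to the applied field. Such a field penalises transverse magnetisation, an effect known from random-field-induced order \cite{Cra}. It allows us to fix the transverse magnetisation and to reward $(\sigma^2)^2-(\sigma^1)^2$. We overcome the second by fixing the transverse magnetisation at $m_*/\sqrt2$. The reward then vanishes in every maximally magnetised phase, and is at most linear in the loss of magnetisation in all others. This forces a true singularity, whatever the intermediate phases may be.

\medskip\noindent
Notation: Superscripts denote components of spins, and $x\sim y$ means that $x$ and $y$ are neighbours. Constants $C$ may depend on $n,d,\beta$ and may change from line to line. Subscripts indicate further dependence.

\subsection{The model}

Throughout, $n\ge2$ and $d\ge3$.

\subsubsection{Finite volume}

Let $d\sigma$ be the uniform probability measure on the unit sphere of $\R^n$. For even $L\ge4$, let $\T_L=(\Z/L\Z)^d$ and $V=L^d$. For $\beta>0$, the model with periodic boundary conditions is defined by
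\begin{equation}
\langle F\rangle_{\beta,L}=\frac1{Z_{\beta,L}}\int F(\sigma)\exp\Big(\beta\sum_{xy}\sigma_x\cdot\sigma_y\Big)\prod_{x\in\T_L}d\sigma_x ,
\end{equation}
where the sum is over edges. The \emph{average spin} and the \emph{two-point function} are
\begin{equation}
\Phi=\frac1V\sum_x\sigma_x,\qquad G_{\beta,L}(x)=\langle\sigma_0^1\sigma_x^1\rangle_{\beta,L}.
\end{equation}
We identify $\T_L$ with the box $[0,L)^d\cap\Z^d$. Deleting the edges which wrap around the box gives the model $\langle\cdot\rangle^{\rm F}_{\beta,L}$ with free boundary conditions.

We use Gaussian domination \cite{FSS}. Orient the edges of $\T_L$ arbitrarily. For any vectors $v_{xy}\in\R^n$,
\begin{equation}\label{eq:GD}
\Big\langle\exp\Big(\beta\sum_{xy}(\sigma_x-\sigma_y)\cdot v_{xy}\Big)\Big\rangle_{\beta,L}\le\exp\Big(\frac\beta2\sum_{xy}|v_{xy}|^2\Big).
\end{equation}
This is often stated for gradients $v$, and the general case follows by orthogonal projection onto the gradients. It implies the infrared bound
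\begin{equation}\label{eq:IR}
\hat G_{\beta,L}(k)\le\frac1{\beta\lambda(k)}\quad(k\ne0),\qquad\lambda(k)=2\sum_{j=1}^d(1-\cos k_j).
\end{equation}

For a box $B$ of side $M$ and a configuration $\tau$ outside $B$, we write $\gamma_B(\cdot\,|\,\tau)$ for the Gibbs distribution in $B$ with boundary condition $\tau$. Counting boundary edges shows that, as measures on the spins in $B$,
\begin{equation}\label{eq:bc}
\gamma_B(\cdot\,|\,\tau)\le e^{8d\beta M^{d-1}}\gamma_B(\cdot\,|\,\tau'),\qquad
\gamma_B(\cdot\,|\,\tau)\le e^{8d\beta M^{d-1}}\langle\cdot\rangle_{\beta,M}.
\end{equation}

\subsubsection{Gibbs measures and the critical point}

Let $\cG_\beta$ be the set of translation-invariant Gibbs measures on $\Z^d$, and let $\cE_\beta$ be the subset of ergodic ones. We need two standard facts \cite[Chapters~4, 14--16]{Geo}.
\begin{enumerate}
\item[(G1)] The set $\cG_\beta$ is nonempty, convex and weakly compact, and each of its elements is a mixture of elements of $\cE_\beta$. If $\beta_L\to\beta$, then $\cG_\beta$ contains every local limit point of $\langle\cdot\rangle_{\beta_L,L}$, and of $\langle\cdot\rangle^{\rm F}_{\beta_L,L}$ viewed from a uniformly chosen site.
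\item[(G2)] Let $O$ be a continuous local function, with translates $O_x$. Then the limit $p(O)=\lim_LV^{-1}\log\langle\exp\sum_xO_x\rangle_{\beta,L}$ exists, and
\[
\lim_{\eps\downarrow0}\frac{p(\eps O)}\eps=\max_{\mu\in\cG_\beta}\mu(O)=\max_{\mu\in\cE_\beta}\mu(O).
\]
\end{enumerate}
For $\mu\in\cG_\beta$, define a vector and a matrix by
\begin{equation}
m(\mu)=\mu(\sigma_0),\qquad Q_{ij}(\mu)=\mu(\sigma_0^i\sigma_0^j).
\end{equation}
The \emph{spontaneous magnetisation} and the \emph{critical point} are
\begin{equation}
m_*(\beta)=\lim_{h\downarrow0}\frac{p(h\sigma_0^1)}h=\max_{\mu\in\cE_\beta}|m(\mu)|,\qquad
\beta_c=\inf\{\beta:m_*(\beta)>0\}.
\end{equation}
We have $0<\beta_c<\infty$, by high-temperature uniqueness and \cite{FSS}.

\subsection{Main results}

\subsubsection{Continuity of the phase transition}

\begin{theorem}\label{thm:gibbs}
Let $n\ge2$, $d\ge3$ and $\beta>0$. Every $\mu\in\cE_\beta$ satisfies $|m(\mu)|=m_*(\beta)$, and is invariant under every element of $O(n)$ which fixes $m(\mu)$.
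\end{theorem}

\begin{theorem}\label{thm:cont}
Let $n\ge2$ and $d\ge3$. The function $m_*$ is continuous on $(0,\infty)$. In particular,
\begin{equation}
m_*(\beta_c)=0,
\end{equation}
and every translation-invariant Gibbs measure at $\beta_c$ is $O(n)$-invariant.
\end{theorem}

\subsubsection{The plateau}

\begin{theorem}\label{thm:plateau}
Let $n\ge2$ and $d\ge3$. Let $L\to\infty$ through even integers, and let $\beta_L\to\beta\in(0,\infty)$.
\begin{enumerate}
\item[(i)] Under $\langle\cdot\rangle_{\beta_L,L}$, the law of $\Phi$ converges to the uniform law on the sphere of radius $m_*(\beta)$.
\item[(ii)] If the distance of $x_L\in\T_L$ from the origin tends to infinity, then
\begin{equation}
G_{\beta_L,L}(x_L)\to\frac{m_*(\beta)^2}n .
\end{equation}
\item[(iii)] With free boundary conditions, $\limsup_L\langle|\Phi|^2\rangle^{\rm F}_{\beta_L,L}\le m_*(\beta)^2$.
\end{enumerate}
\end{theorem}

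By Theorem~\ref{thm:cont}, the plateau therefore tends to zero in every window which shrinks to $\beta_c$. In such a window $\langle|\Phi|^2\rangle\to0$ for both boundary conditions.

\subsection{Open problems}

\noindent{\bf Problem A.} Find the rate in Theorem~\ref{thm:plateau}(ii) at $\beta_c$. For $d>4$, the conjecture of \cite{PS} is $V^{-1/2}$.

\smallskip\noindent{\bf Problem B.} Prove for all $n$ that $\cE_\beta$ is a single orbit of $O(n)$. This would give continuity of the energy, which we do not prove.

\smallskip\noindent{\bf Problem C.} Prove that equality holds in Theorem~\ref{thm:plateau}(iii).

\subsection{Guide to paper}

In Section~\ref{sec:red}, we deduce the main results from two propositions. Proposition~\ref{prop:sym} describes the symmetry of ergodic measures and is proved in Section~\ref{sec:ising}. Proposition~\ref{prop:an} states that a certain maximum over ergodic measures is analytic in the field, and is proved in Section~\ref{sec:noise}. It needs a Lee--Yang theorem for all $n$, whose proof is in Appendix~\ref{sec:LY}.

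\section{Reduction of proof of main results}\label{sec:red}

\subsection{Local averages}

Let $a$ be the step distribution of the lazy simple random walk. Its Fourier transform $\hat a(k)=1-\lambda(k)/(4d)$ lies in $[0,1]$ and equals $1$ only at $k=0$. For $K\ge1$, define
\begin{equation}
A_K\sigma=a^{*K}*\sigma,\qquad Y_x=\sigma_x-(A_K\sigma)_x .
\end{equation}
Let $\mu\in\cE_\beta$. The spectral measure of the stationary field $(\sigma^j_x)_x$ has total mass $Q_{jj}(\mu)$ and an atom of mass $m_j(\mu)^2$ at $k=0$. Hence, as $K\to\infty$,
\begin{equation}\label{eq:spec}
\mu\big(|(A_K\sigma)_0-m(\mu)|^2\big)\to0,\qquad
\mu\big((Y_0^j)^2\big)\uparrow Q_{jj}(\mu)-m_j(\mu)^2 .
\end{equation}

The next lemma shows that no boundary condition can create a rapidly varying magnetisation. For a box $B$, let $B^\circ$ be the set of sites at graph distance more than $K$ from the complement of $B$.

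\begin{lemma}\label{lem:slow}
There is a constant $C_K$, independent of $\beta$, such that for every box $B$ of even side $M\ge4$ and every $\tau$,
\begin{equation}
\sum_{x\in B^\circ}|\gamma_B(Y_x\,|\,\tau)|^2\le C_KM^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b_x=\gamma_B(\sigma_x|\tau)$. Put $v_{xy}=b_x-b_y$ on the edges inside $B$, and $v_{xy}=0$ on the wrap-around edges of $\T_M$. By Jensen's inequality, \eqref{eq:bc} and \eqref{eq:GD},
\[
\beta\sum_{xy}|v_{xy}|^2\le\log\gamma_B\big(e^{\beta\sum_{xy}(\sigma_x-\sigma_y)\cdot v_{xy}}\,\big|\,\tau\big)\le8d\beta M^{d-1}+\frac\beta2\sum_{xy}|v_{xy}|^2 .
\]
Thus $\sum|v_{xy}|^2\le16dM^{d-1}$. For $x\in B^\circ$, the vector $\gamma_B(Y_x|\tau)$ is an average of sums of at most $K$ terms $\pm v_{yz}$, with $y,z$ within distance $K$ of $x$. The claim follows by Cauchy--Schwarz.
\end{proof}

\subsection{Two propositions}

\begin{proposition}\label{prop:sym}
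Let $\mu\in\cE_\beta$ and $m=m(\mu)$. Then $\mu$ is invariant under every element of $O(n)$ which fixes $m$. If $m=0$ then $Q(\mu)=I/n$. If $m\neq0$ then there is a $q\in(0,1]$ such that
\begin{equation}\label{eq:Q}
Q(\mu)=\frac{1-q}n\,I+q\,\frac{mm^T}{|m|^2}.
\end{equation}
\end{proposition}

Fix $\beta$ and write $m_*=m_*(\beta)$. Let $\cK$ be the closure of $\{(m(\mu),Q(\mu)):\mu\in\cE_\beta\}$. For $0\le r\le m_*$, let
\[
\cK_r=\{(m,Q)\in\cK:(m_2,\dots,m_n)=(r,0,\dots,0)\}.
\]
This set is compact, and it is nonempty because $\cE_\beta$ is invariant under rotations. Define
\begin{equation}
\psi_r(\eta)=\max_{(m,Q)\in\cK_r}\big(Q_{22}-Q_{11}+\eta m_1\big)\qquad(\eta\ge0).
\end{equation}

\begin{proposition}\label{prop:an}
For every $r\in[0,m_*]$, the function $\psi_r$ is continuous on $[0,\infty)$ and real-analytic on $(0,\infty)$.
\end{proposition}

\subsection{Proof of main results}

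\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
The invariance is part of Proposition~\ref{prop:sym}. For the statement about $|m(\mu)|$ we may assume that $m_*>0$. Every point of $\cK$ with $m\ne0$ has the form \eqref{eq:Q} with $q\in[0,1]$. On $\cK_r$ this gives
\begin{equation}\label{eq:angle}
Q_{22}-Q_{11}=q\,\frac{r^2-m_1^2}{r^2+m_1^2}\qquad(m\neq0).
\end{equation}

\smallskip\noindent\emph{Step 1: no $\mu\in\cE_\beta$ has $m_*/\sqrt2\le|m(\mu)|<m_*$.}
Take $r=m_*/\sqrt2$. On $\cK_r$ we have $|m_1|\le r$, so by \eqref{eq:angle},
\[
Q_{22}-Q_{11}\le\frac{r^2-m_1^2}{r^2}\le\frac2r(r-m_1).
\]
The value $m_1=r$ is attained, by a rotated measure of maximal magnetisation, and there $Q_{22}-Q_{11}=0$. Hence $\psi_r(\eta)=\eta r$ for all $\eta\ge2/r$. By Proposition~\ref{prop:an}, the same formula holds for all $\eta\ge0$, so $\psi_r(0)=0$.

Suppose that $\mu\in\cE_\beta$ has $r\le|m(\mu)|<m_*$. Rotate it so that $m(\mu)=(m_1,r,0,\dots,0)$ with $0\le m_1<r$. Since $q>0$ for $\mu$, \eqref{eq:angle} gives $\psi_r(0)>0$. This is a contradiction.

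\smallskip\noindent\emph{Step 2: no $\mu\in\cE_\beta$ has $|m(\mu)|<m_*/\sqrt2$.}
Suppose that $\mu$ does, and take $r=|m(\mu)|$. Let $b=(m_*^2-r^2)^{1/2}$, so that $b>r$, and let $b'=(m_*^2/2-r^2)^{1/2}<b$. By Step~1, each point of $\cK_r$ has either $m_1=b$ or $m_1\le b'$. Since $|Q_{22}-Q_{11}|\le1$, for $\eta\ge2/(b-b')$ we have
\[
\psi_r(\eta)=c+\eta b,\qquad c=\max\{Q_{22}-Q_{11}:(m,Q)\in\cK_r,\ m_1=b\}.
\]
By Proposition~\ref{prop:an}, $\psi_r(0)=c$.

We claim that $c<0$. By (G1), a point at which $c$ is attained equals $(m(\mu'),Q(\mu'))$ for some $\mu'\in\cG_\beta$. The vector $m(\mu')$ is an extreme point of the ball of radius $m_*$. Therefore almost every ergodic component of $\mu'$ has the same magnetisation as $\mu'$. For each such component, \eqref{eq:angle} is strictly negative, because $q>0$ and $b>r$. This proves the claim.

On the other hand, we can rotate $\mu$ so that $m(\mu)=(0,r,0,\dots,0)$. Proposition~\ref{prop:sym} then gives $Q_{22}(\mu)\ge Q_{11}(\mu)$, also when $r=0$. Thus $\psi_r(0)\ge0$, a contradiction.
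\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Write $\langle\cdot\rangle=\langle\cdot\rangle_{\beta_L,L}$. By Theorem~\ref{thm:gibbs}, \eqref{eq:spec} and ergodic decomposition, every $\mu\in\cG_\beta$ satisfies
\begin{equation}\label{eq:local}
\lim_{K\to\infty}\mu\big((|(A_K\sigma)_0|-m_*)^2\big)=0 .
\end{equation}
By \eqref{eq:IR},
\begin{equation}\label{eq:lowmodes}
\limsup_{L\to\infty}\big\langle|(A_K\sigma)_0-\Phi|^2\big\rangle\le\frac n\beta\int_{[-\pi,\pi]^d}\frac{\hat a(k)^{2K}}{\lambda(k)}\frac{dk}{(2\pi)^d},
\end{equation}
and the right-hand side tends to zero as $K\to\infty$ because $d\ge3$.

(i) Along any subsequence on which $\langle\cdot\rangle$ converges locally, the limit is in $\cG_\beta$. Then \eqref{eq:local} and \eqref{eq:lowmodes} give $\langle(|\Phi|-m_*)^2\rangle\to0$. The law of $\Phi$ is $O(n)$-invariant, so (i) follows.

(ii) Let $x=x_L$. By translation invariance, $\langle\Phi\cdot\sigma_x\rangle=\langle|\Phi|^2\rangle$, so
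\begin{equation}\label{eq:three}
nG_{\beta_L,L}(x)=\langle|\Phi|^2\rangle+\langle((A_K\sigma)_0-\Phi)\cdot\sigma_x\rangle+\langle Y_0\cdot\sigma_x\rangle .
\end{equation}
Fix a box $B$ of large even side $M$. For large $L$, the boxes $B$ and $B+x$ are disjoint, and hence
\[
\langle Y_0\cdot\sigma_x\rangle=\frac1{|B^\circ|}\sum_{y\in B^\circ}\big\langle\gamma_B(Y_y\,|\,\sigma)\cdot\sigma_{y+x}\big\rangle .
\]
By Lemma~\ref{lem:slow}, this is $O_K(M^{-1/2})$. So the last term in \eqref{eq:three} tends to zero as $L\to\infty$. The middle term is controlled by \eqref{eq:lowmodes}, and the first tends to $m_*^2$ by (i). Letting $K\to\infty$ proves (ii).

(iii) In the box of side $L$, the average of $(A_K\sigma)_x$ over sites at distance more than $K$ from the complement differs from $\Phi$ by $O(K/L)$. By convexity and (G1), there is a $\mu\in\cG_\beta$ such that $\limsup_L\langle|\Phi|^2\rangle^{\rm F}_{\beta_L,L}\le\mu(|(A_K\sigma)_0|^2)$ for every $K$. Now apply \eqref{eq:local}.
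\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $\beta_j\to\beta$. By Theorem~\ref{thm:plateau}(i) at the fixed value $\beta_j$, we can choose an increasing sequence $L_j$ such that $\langle|\Phi|\rangle_{\beta_j,L_j}$ is within $1/j$ of $m_*(\beta_j)$. By the same theorem, $\langle|\Phi|\rangle_{\beta_j,L_j}\to m_*(\beta)$. Thus $m_*$ is continuous. It vanishes on $(0,\beta_c)$ and therefore at $\beta_c$. The last assertion follows from Theorem~\ref{thm:gibbs} and (G1).
\end{proof}

\section{The embedded Ising model: proof of Proposition~\ref{prop:sym}}\label{sec:ising}

We use the Ising model formed by the signs of one spin component, as in Wolff's algorithm \cite{Wol}. Fix $\mu\in\cE_\beta$ and a unit vector $e$, and write
\[
\sigma_x=s_x\rho_xe+\sigma_x^\perp,\qquad s_x=\pm1,\quad\rho_x=|\sigma_x\cdot e|,\quad\sigma^\perp_x\cdot e=0 .
\]
Almost surely, $0<\rho_x<1$ for all $x$. Let $\cF_e$ be the $\sigma$-algebra generated by all $\rho_x$ and $\sigma^\perp_x$. For a finite set $A$, let $s_A=\prod_{x\in A}s_x$.

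Given $\cF_e$ and the signs outside a box $B$, the signs in $B$ form an Ising model with couplings $\beta\rho_x\rho_y>0$. We write $[\,\cdot\,]_B$ for its expectation, and $[\,\cdot\,]_B^+$ for the expectation with all outside signs replaced by $+$. Let $B\uparrow\Z^d$. By Griffiths' inequalities for the Ising model, $[s_A]_B^+$ decreases to a limit $[s_A]^+$, which is a function of $(\rho_x)$. By backward martingale convergence, $[s_A]_B$ converges almost surely to a limit $[s_A]$. Both limits are covariant under translations, and $\mu([s_A]\,|\,\cF_e)=\mu(s_A\,|\,\cF_e)$.

Griffiths' inequalities also give $|[s_A]|\le[s_A]^+$, and $[s_A]^+>0$ when $|A|$ is even. Finally, we use Lebowitz's inequality \cite{Leb}, which compares plus boundary conditions with arbitrary ones:
\begin{equation}\label{eq:Leb}
[s_As_{A'}]^+-[s_As_{A'}]\ \ge\ \big|[s_A]^+[s_{A'}]-[s_{A'}]^+[s_A]\big| .
\end{equation}

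The next lemma uses the fact that the couplings themselves fluctuate under $\mu$.

\begin{lemma}\label{lem:energy}
Almost surely, $[s_xs_y]=[s_xs_y]^+$ for every edge $xy$.
\end{lemma}

\begin{proof}
Let $T_\delta$ be the flow on the sphere generated by the vector field
\[
X(\sigma)=(\sigma\cdot e)\big(e-(\sigma\cdot e)\sigma\big),
\]
which is the spherical gradient of $\frac12(\sigma\cdot e)^2$. For a box $B$ of side $M$, let
\[
S=\sum_{x\in B}\Big(\operatorname{div}X(\sigma_x)+\beta\sum_{y\sim x}X(\sigma_x)\cdot\sigma_y\Big).
\]
In the partition function on $B$, make the change of variables $\sigma_x\mapsto T_\delta\sigma_x$ for all $x\in B$. This multiplies the integrand by $\exp(\delta S+O(\delta^2M^d))$ and leaves the integral unchanged. Hence, for every $\tau$ and $|\delta|\le1$,
\begin{equation}\label{eq:score}
\gamma_B(e^{\delta S}\,|\,\tau)\le e^{C\delta^2M^d}.
\end{equation}
Letting $\delta\to0$ from both sides gives $\gamma_B(S|\tau)=0$.

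Next, $\operatorname{div}X(\sigma_x)$ depends only on $\rho_x$, and
\[
X(\sigma_x)\cdot\sigma_y=\phi_{xy}s_xs_y-\rho_x^2\,\sigma_x^\perp\cdot\sigma_y^\perp,\qquad\phi_{xy}=\rho_x(1-\rho_x^2)\rho_y>0 .
\]
So $S$ is the sum of an $\cF_e$-measurable function and $\beta\sum_{x\in B}\sum_{y\sim x}\phi_{xy}s_xs_y$.

Let $\tau^+$ be $\tau$ with all signs replaced by $+$. Define $\tilde\gamma$ by sampling from $\gamma_B(\cdot|\tau)$, replacing $\tau$ by $\tau^+$, and resampling the signs in $B$ from $[\,\cdot\,]_B^+$. This resampling leaves $\gamma_B(\cdot|\tau^+)$ invariant, so \eqref{eq:bc} implies $\tilde\gamma\le e^{CM^{d-1}}\gamma_B(\cdot|\tau^+)$. By Jensen's inequality and \eqref{eq:score},
\[
\delta\tilde\gamma(S)\le CM^{d-1}+C\delta^2M^d .
\]
Take $\delta=M^{-1/2}$, subtract $\gamma_B(S|\tau)=0$, and average over $\tau$ with respect to $\mu$. The $\cF_e$-measurable part of $S$ cancels, and we obtain
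\[
\beta\sum_{x\in B}\sum_{y\sim x}\mu\big(\phi_{xy}([s_xs_y]_B^+-s_xs_y)\big)\le CM^{d-1/2}.
\]
Each summand is at least $\mu(\phi_{xy}([s_xs_y]^+-[s_xs_y]))$, which is nonnegative and translation invariant. Dividing by $M^d$ and letting $M\to\infty$ shows that it is zero. This proves the lemma, since $\phi_{xy}>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
Suppose that $[s_A]=[s_A]^+$, and let $A'$ be an edge. Apply \eqref{eq:Leb} to the sets $A\triangle A'$ and $A'$. The left-hand side vanishes, and $[s_{A'}]=[s_{A'}]^+>0$ by Lemma~\ref{lem:energy}. Therefore $[s_{A\triangle A'}]=[s_{A\triangle A'}]^+$. Starting from the empty set, we find that $[s_A]=[s_A]^+$ for all even sets $A$. A second use of \eqref{eq:Leb} now gives
\begin{equation}\label{eq:odd}
[s_A]^+[s_{A'}]=[s_{A'}]^+[s_A]\qquad(|A|,|A'|\text{ odd}).
\end{equation}

Since $[s_A]^+\ge[s_{A'}]^+[s_{A\triangle A'}]^+$, the numbers $[s_A]^+$ with $|A|$ odd are either all zero or all positive. By ergodicity, one of these alternatives holds almost surely. In the first case, $[s_A]=0$ for all odd $A$. In the second case, \eqref{eq:odd} shows that $[s_A]/[s_A]^+$ does not depend on the odd set $A$. This ratio is then translation invariant, and hence almost surely constant. In either case there is a constant $c$ such that
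\begin{equation}\label{eq:c}
\mu(s_A\,|\,\cF_e)=c\,[s_A]^+\quad(|A|\text{ odd}),\qquad m\cdot e=c\,\mu(\rho_0[s_0]^+).
\end{equation}

If $m\cdot e=0$, then \eqref{eq:c} shows that $\mu(s_A|\cF_e)=0$ for all odd $A$. So $\mu$ is invariant under the reflection which reverses $e$. The reflections with $e\perp m$ generate the stabiliser of $m$ in $O(n)$, and this proves the invariance. It follows that $Q(\mu)=I/n$ if $m=0$. If $m\ne0$, it follows that \eqref{eq:Q} holds for some real $q$, and $q\le1$ because $Q(\mu)$ is positive semi-definite.

It remains to prove that $q>0$ when $m\neq0$. If $m\cdot e\ne0$, then the second case holds, and \eqref{eq:c} gives
\[
\mu(\sigma_0\cdot e\,|\,\cF_e)=(m\cdot e)\,w_e,\qquad w_e=\frac{\rho_0[s_0]^+}{\mu(\rho_0[s_0]^+)} .
\]
Here $w_e$ is a bounded, almost surely positive function of $(|\sigma_x\cdot e|)_x$. Choose a unit vector $v\perp m$, and let $e,e'=(m/|m|\pm v)/\sqrt2$. These vectors are orthogonal, so $\sigma_0\cdot e'$ is $\cF_e$-measurable and $w_e$ is $\cF_{e'}$-measurable. Conditioning first on $\cF_e$ and then on $\cF_{e'}$ gives
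\[
\frac q2=\mu\big((\sigma_0\cdot e)(\sigma_0\cdot e')\big)=(m\cdot e)\,\mu\big(w_e\,\sigma_0\cdot e'\big)=\frac{|m|^2}2\,\mu(w_ew_{e'})>0 .\qedhere
\]
\end{proof}

\section{Random transverse fields: proof of Proposition~\ref{prop:an}}\label{sec:noise}

We obtain $\psi_r$ as a limit of rescaled quenched free energies. Each of these belongs to a class of analytic functions which is closed under limits.

\subsection{Analyticity in finite volume}

The following Lee--Yang theorem is proved in Appendix~\ref{sec:LY}. Let
\begin{equation}\label{eq:tube}
\Omega_n=\{z=(z_1,z')\in\C\times\C^{n-1}:\Re z_1>|\Im z'|\}.
\end{equation}

\begin{theorem}\label{thm:LY}
Let $n\ge2$, let $\Lambda$ be a finite set, and let $J_{xy}\ge0$ and $t\ge0$. If $z_x\in\Omega_n$ for all $x\in\Lambda$, then
\[
\int\exp\Big(\sum_{xy}J_{xy}\sigma_x\cdot\sigma_y+\sum_x\big(t(\sigma_x^1)^2+z_x\cdot\sigma_x\big)\Big)\prod_{x\in\Lambda}d\sigma_x\ne0 .
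\]
\end{theorem}

In particular, arbitrary real fields in the directions $2,\dots,n$ are allowed.

Let $\cC$ be the set of continuous $\psi:[0,\infty)\to\R$ with the following property. On $(0,\infty)$, the derivative $\psi'$ takes values in $[0,1]$ and is the restriction of a holomorphic function $g$ on $\{\Re\eta>0\}$ with $\Re g\ge0$. Every $\psi\in\cC$ is $1$-Lipschitz. By Carath\'eodory's inequality, the functions $g$ are uniformly bounded on compact subsets of the half-plane. Hence $\cC$ is closed under averages and, by Montel's theorem, under finite pointwise limits. It is also closed under addition of constants. We will prove that $\psi_r\in\cC$.

Fix $K\geq1$, numbers $t,u_2,\dots,u_n\ge0$, and $f\in\R$. Let $(\zeta_x^j)$ be independent standard Gaussian variables, with expectation $\E$. For $\eps>0$ and $\eta\ge0$, define
\begin{align}
O_x&=t(\sigma_x^1)^2+f\sigma^2_x+\eta\sigma_x^1,&
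W_x&=\eps O_x+\sum_{j=2}^n\sqrt{2\eps u_j}\,\zeta_x^jY_x^j,\\
D_x&=\sum_{j=2}^nu_j(Y_x^j)^2,&
\Psi_{L,\eps}(\eta)&=\frac1{\eps V}\,\E\log\Big\langle\exp\sum_{x\in\T_L}W_x\Big\rangle_{\beta,L}.
\end{align}
(In $O_x$, the symbol $\sigma_x^2$ is the second component of $\sigma_x$.)

\begin{lemma}\label{lem:inC}
For $L>2K$ and $\eps>0$, we have $\Psi_{L,\eps}\in\cC$.
\end{lemma}

\begin{proof}
Fix $\zeta$, and let $Z(h)$ denote $\langle\exp\sum_xW_x\rangle_{\beta,L}$ as a function of $h=\eps\eta\in\C$. The terms containing $\zeta$ or $f$ are real fields in the directions $2,\dots,n$. So Theorem~\ref{thm:LY} gives $Z(h)\ne0$ for $\Re h>0$. The function $Z$ is entire of exponential type, and it is even because of the symmetry $\sigma^1\mapsto-\sigma^1$. By Hadamard's theorem, $Z(h)=Z(0)\prod_i(1+h^2/y_i^2)$ with $y_i>0$. The $\eta$-derivative of $(\eps V)^{-1}\log Z$ is therefore
\[
\frac1V\sum_i\Big(\frac1{h+\sqrt{-1}\,y_i}+\frac1{h-\sqrt{-1}\,y_i}\Big),
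\]
which has nonnegative real part when $\Re h>0$. For real $h$ it is an expectation of $\Phi^1$, so it is at most $1$. Now average over $\zeta$.
\end{proof}

\subsection{The free energy to first order}

\begin{lemma}\label{lem:first}
Let $\Psi^{K}(\eta)=\max_{\mu\in\cE_\beta}\mu(O_0+D_0)$. For each $\eta\ge0$,
\[
\lim_{\eps\downarrow0}\limsup_{L\to\infty}|\Psi_{L,\eps}(\eta)-\Psi^K(\eta)|=0 .
\]
\end{lemma}

\begin{proof}
\emph{Upper bound.} By Jensen's inequality we may move $\E$ inside the logarithm. The Gaussian integral gives
\[
\Psi_{L,\eps}(\eta)\le\frac1{\eps V}\log\Big\langle\exp\Big(\eps\sum_x(O_x+D_x)\Big)\Big\rangle_{\beta,L},
\]
and the upper bound follows from (G2).

\smallskip\noindent\emph{Lower bound.} Let $\mu\in\cE_\beta$, and let $M$ be large and even. Consider those translates $B$ of $[0,M)^d$ by $(M+1)\Z^d$ which lie in $[0,L)^d$. No two of them are adjacent. The function $W_B=\sum_{x\in B^\circ}W_x$ depends only on the spins in $B$.

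We first discard the terms $W_x$ with $x\notin\bigcup B^\circ$. The logarithm in $\Psi_{L,\eps}$ is convex in $\zeta$, so setting these $\zeta_x$ equal to zero can only decrease its expectation. For large $L$, the discarded terms $\eps O_x$ change $\Psi_{L,\eps}$ by at most $C'/M$. Here and below, $C'$ depends on the fixed parameters and $\eta$, but not on $M,\eps,L$.

By \eqref{eq:bc}, the marginal of $\mu$ on $[0,L)^d$ is at most $e^{CL^{d-1}}\langle\cdot\rangle_{\beta,L}$. Under $\mu$, the boxes are conditionally independent given the spins outside them. Therefore, by Jensen's inequality,
\[
\log\big\langle e^{\sum_BW_B}\big\rangle_{\beta,L}+CL^{d-1}\ \ge\ \log\mu\Big(\prod_B\gamma_B(e^{W_B}|\sigma)\Big)\ \ge\ \sum_B\mu\big(\log\gamma_B(e^{W_B}|\sigma)\big).
\]
It follows that, for one such box $B$,
\begin{equation}\label{eq:block}
\liminf_{L\to\infty}\Psi_{L,\eps}(\eta)\ge\frac1{\eps(M+1)^d}\,\E\,\mu\big(\log\gamma_B(e^{W_B}|\sigma)\big)-\frac{C'}M .
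\end{equation}

The logarithm in \eqref{eq:block} equals the mean of $W_B$ plus half its variance, up to an error $O(\|W_B\|_\infty^3)$. Averaging over $\zeta$, we find that uniformly in $\tau$,
\[
\E\log\gamma_B(e^{W_B}|\tau)=\eps\sum_{x\in B^\circ}\Big(\gamma_B(O_x+D_x|\tau)-\sum_{j=2}^nu_j\,\gamma_B(Y_x^j|\tau)^2\Big)+O_M(\eps^{3/2}).
\]
By Lemma~\ref{lem:slow}, the subtracted terms sum to at most $C'M^{d-1}$. Thus
\[
\liminf_{\eps\downarrow0}\liminf_{L\to\infty}\Psi_{L,\eps}(\eta)\ge\frac{|B^\circ|}{(M+1)^d}\,\mu(O_0+D_0)-\frac{C'}M .
\]
Let $M\to\infty$ and maximise over $\mu$.
\end{proof}

\subsection{Fixing the transverse magnetisation}

\begin{proof}[Proof of Proposition~\ref{prop:an}]
All the functions in Lemma~\ref{lem:first} are $1$-Lipschitz in $\eta$. A diagonal argument therefore shows that $\Psi^K$ is a pointwise limit of functions $\Psi_{L,\eps}$. By Lemma~\ref{lem:inC}, $\Psi^K\in\cC$.

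Let $K\to\infty$. The convergence in \eqref{eq:spec} is increasing, so it commutes with the supremum over $\mu$. Hence $\cC$ contains the function
\begin{equation}\label{eq:Gamma}
\eta\mapsto\max_{(m,Q)\in\cK}\Big(tQ_{11}+\sum_{j=2}^nu_j(Q_{jj}-m_j^2)+fm_2+\eta m_1\Big).
\end{equation}
For $u>0$, choose
\[
t=u,\qquad u_2=u+2,\qquad u_j=u+1\quad(j\ge3),\qquad f=2(u+2)r .
\]
The spins have unit length, so $Q$ has trace $1$. After subtraction of the constant $u+1+(u+2)r^2$, the function \eqref{eq:Gamma} becomes
\[
\eta\mapsto\max_{(m,Q)\in\cK}\Big(Q_{22}-Q_{11}+\eta m_1-(u+2)(m_2-r)^2-(u+1)\sum_{j\ge3}m_j^2\Big).
\]
Since $\cK$ is compact and $\cK_r$ is nonempty, this converges pointwise to $\psi_r$ as $u\to\infty$. Therefore $\psi_r\in\cC$, which proves the proposition.
\end{proof}

\appendix

\section{Zeros of the partition function: proof of Theorem~\ref{thm:LY}}\label{sec:LY}

The theorem of Lee and Yang \cite{LY} was extended to isotropic models with $n=2,3$, including transverse fields, in work of Asano, Suzuki and Fisher, and Dunlop; see \cite{Dun79} and the survey \cite{FR}. For general $n$, Lieb and Sokal \cite{LS} developed the approach through differential operators acting on zero-free functions, but their result requires anisotropic couplings. Kozitsky \cite{Koz} treats even $n$ on a chain, and records the isotropic case $n\ge4$ as a conjecture in a recent book of Simon. We know of no published proof of that case, so we give a complete one.

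The main step is the next lemma, whose case $k=1$ is classical \cite{dB}. For $k\ge1$, define $\Omega_k$ as in \eqref{eq:tube}, and let $\Delta=\sum_{j=1}^k\partial_j^2$.

\begin{lemma}\label{lem:heat}
If a polynomial $P$ on $\C^k$ has no zero in $\Omega_k$, then neither does $e^{t\Delta}P$, for any $t\ge0$.
\end{lemma}

\begin{proof}
Let $\cS$ be the set of polynomials of degree at most $N$ with no zero in $\Omega_k$. We begin with two observations.

First, if $P\in\cS$ then $\partial_1P$ is either in $\cS$ or identically zero. Indeed, factorising $P$ in the variable $z_1$ shows that $\Re(\partial_1P/P)\ge0$ on the connected set $\Omega_k$. By the open mapping theorem, this ratio vanishes nowhere or everywhere.

Second, let $e_1=(1,0,\dots,0)$ and $\omega(z)=(\Re z_1)^2-|\Im z'|^2$. The domain $\Omega_k$ is preserved by translations in $i\R\times\R^{k-1}$, by positive dilations, by real rotations of $z'$, and by the maps
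\[
(z_1,z_2)\mapsto(z_1\cosh\theta-iz_2\sinh\theta,\ iz_1\sinh\theta+z_2\cosh\theta),\qquad\theta\in\R .
\]
These last maps are complex orthogonal, and they act on $(\Re z_1,\Im z_2)$ as Lorentz boosts. So for each $z\in\Omega_k$ there is an affine bijection $A$ of $\Omega_k$ with $A(e_1)=z$, whose linear part is $\omega(z)^{1/2}$ times a complex orthogonal matrix. For $P\in\cS$ we have $P\circ A\in\cS$, and
\begin{equation}\label{eq:cov}
e^{s\Delta}(P\circ A)=(e^{s\omega(z)\Delta}P)\circ A .
\end{equation}

Suppose that the lemma fails in degree $N$. By \eqref{eq:cov},
\[
t_0=\inf\{t\ge0:(e^{t\Delta}P)(e_1)=0\text{ for some }P\in\cS\}
\]
is finite. By Hurwitz's theorem, the elements of $\cS$ of norm one form a compact set. So the infimum is attained, and $t_0>0$. By \eqref{eq:cov} again,
\begin{equation}\label{eq:barrier}
(e^{t\Delta}P)(z)\ne0\qquad\text{if }P\in\cS,\ z\in\Omega_k\text{ and }0\le t<t_0\,\omega(z).
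\end{equation}

Let $P$ attain the infimum, and write $P_t=e^{t\Delta}P$. By \eqref{eq:barrier}, the polynomial $z_1\mapsto P_{t_0}(z_1,0)$ has no zero with $\Re z_1>1$. It has a zero at $z_1=1$, of some multiplicity $j\geq1$. By the first observation we may replace $P$ by $\partial_1^{j-1}P$, and so assume that this zero is simple. Near $(z',t)=(0,t_0)$ there is then a holomorphic function $\varphi$ with
\[
P_t(\varphi(z',t),z')=0,\qquad\varphi(0,t_0)=1 .
\]
For real $t$, \eqref{eq:barrier} gives
\[
\Re\varphi(z',t)\le\big(t/t_0+|\Im z'|^2\big)^{1/2},
\]
with equality at $(0,t_0)$. Comparing derivatives at that point, and writing $\nabla'$ and $\Delta'$ for derivatives in $z'$, we get
\begin{equation}\label{eq:touch}
\Re\partial_t\varphi=\frac1{2t_0},\qquad\nabla'\varphi=0,\qquad\Re\Delta'\varphi\le0 .
\end{equation}
The last inequality holds because $\Re\varphi(\cdot,t_0)$ has a local maximum at $0$ along real $z'$.

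On the other hand, we can differentiate the equation for $\varphi$. Using $\partial_tP_t=\Delta P_t$ and $\nabla'\varphi=0$, we find at the same point that
\[
\partial_t\varphi=\Delta'\varphi-\frac{\partial_1^2P_{t_0}}{\partial_1P_{t_0}}(e_1)=\Delta'\varphi-\sum_l\frac2{1-y_l},
\]
where the $y_l$ are the other zeros of $P_{t_0}(\cdot,0)$. Since $\Re y_l\le1$, the right-hand side has nonpositive real part. This contradicts \eqref{eq:touch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LY}]
The classical product formula for Bessel functions gives
\[
F(z):=\int e^{z\cdot\sigma}d\sigma=\prod_{l\ge1}\Big(1+\frac{z\cdot z}{j_l^2}\Big),
\]
where the $j_l$ are the positive zeros of $J_{n/2-1}$ and $z\cdot z=\sum_iz_i^2$. Let $F_N$ be the product of the first $N$ factors. Then $|F_N(z)|\le F(|z|e_1)\le e^{|z|}$.

The polynomial $F_N$ has no zero in $\Omega_n$. To see this, write $z=(a+ib,c+ic')$ with $a>|c'|$. If $z\cdot z$ is real, then $ab=-c\cdot c'$, so $|b|\le|c|$ and $z\cdot z\ge a^2-|c'|^2>0$.

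For unit spins, $\sigma_x\cdot\sigma_y=\frac12|\sigma_x+\sigma_y|^2-1$. Let $\xi_{xy}=\xi_{yx}\in\R^n$ and $\chi_x\in\R$ be independent standard Gaussians. Up to a positive constant, the integral in the theorem is then
\[
Z(z)=\E\prod_{x\in\Lambda}F\Big(z_x+\sqrt{2t}\,\chi_xe_1+\sum_y\sqrt{J_{xy}}\,\xi_{xy}\Big).
\]
Let $Z_N$ be the same expression with $F_N$ in place of $F$. It is obtained from the polynomial $\prod_xF_N(z_x)$, which has no zero in $\Omega_n^\Lambda$, by applying in turn the operators
\[
\exp\Big(\frac{J_{xy}}2\sum_{i=1}^n(\partial_{z_{x,i}}+\partial_{z_{y,i}})^2\Big)\qquad\text{and}\qquad\exp\big(t\,\partial^2_{z_{x,1}}\big).
\]

Each operator preserves the class of polynomials $P$ with no zero in $\Omega_n^\Lambda$. For the second, fix all variables other than $z_{x,1}$ and apply Lemma~\ref{lem:heat} with $k=1$ to a translated half-plane. For the first, fix $z\in\Omega_n^\Lambda$, and choose $\delta>0$ so small that $z_x-\delta e_1$ and $z_y-\delta e_1$ lie in $\Omega_n$. Since $\Omega_n$ is a convex cone, the polynomial
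\[
w\mapsto P(\dots,z_x-\delta e_1+w,\dots,z_y-\delta e_1+w,\dots)
\]
has no zero in $\Omega_n$. Apply Lemma~\ref{lem:heat} to it with $k=n$, and evaluate at $w=\delta e_1$.

Thus $Z_N$ has no zero in $\Omega_n^\Lambda$. By dominated convergence, $Z_N\to Z$ locally uniformly. Since $Z$ is positive at real points, Hurwitz's theorem completes the proof.
\end{proof}

\end{document}
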